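\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\renewcommand{\mathbb}{\mathbf}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[subsection]{Remark}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\Z}{\mathbb{Z}}\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}\newcommand{\A}{\mathbb{A}}\newcommand{\T}{\mathbb{T}}
\newcommand{\Qp}{\Q_p}\newcommand{\cO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}\newcommand{\n}{\mathfrak{n}}
\newcommand{\rbar}{\overline{r}}\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\sigmabar}{\overline{\sigma}}\newcommand{\eps}{\overline{\varepsilon}}
\newcommand{\Fpbar}{\overline{\F}_p}\newcommand{\Zpbar}{\overline{\Z}_p}
\newcommand{\tH}{\widetilde{H}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\GU}{GU}
\DeclareMathOperator{\JH}{JH}\DeclareMathOperator{\Ind}{Ind}
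\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[Lifts of sums of characters]{Potentially crystalline lifts of sums of
characters and the mod $p$ cohomology of unipotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a uniform construction of Serre weights for sums of $n$ mod~$p$ characters
of the absolute Galois group of a $p$-adic field $K$. If the corresponding character
of the diagonal torus occurs in the cohomology $H^*(N(\cO_K),\sigma)$ of the
unipotent group, then the sum has a potentially crystalline lift of every type whose
reduction contains $\sigma$. There is no hypothesis on $n$, $p$ or $K$, and no
genericity hypothesis. The lifts come from congruences with torsion classes in the
boundary cohomology of unitary Shimura varieties.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
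\tableofcontents

\section{Introduction}

Fix a prime $p$, a $p$-adic field $K$ with residue field $k$, and an integer
$n\ge1$. In its geometric form \cite{EG}, the Breuil--M\'ezard conjecture attaches to
each Serre weight $\sigma$ a cycle on the moduli stack of $n$-dimensional mod $p$
representations of $G_K$. If $W(\rbar)$ is the set of weights whose cycles pass
through $\rbar$, then $\rbar$ should have a potentially crystalline lift of Hodge
type $\lambda$ and inertial type $\tau$ exactly when $W(\rbar)$ meets the set
$\JH(\sigmabar(\lambda,\tau))$ of Jordan--H\"older factors of the reduction of the
corresponding locally algebraic type. (Our conventions are collected in
Section~\ref{sec:notation}.)

For $n=2$, Caraiani, Emerton, Gee and Savitt \cite{CEGS} identify these cycles and
describe all of their points in terms of the weight part of Serre's conjecture. In
higher dimension, deciding which lifts exist is a hard problem even when $\rbar$ is a
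sum of characters. Most of the expected lifts are not reducible, and integral $p$-adic
Hodge theory gives little access to them when the Hodge--Tate weights are large or
$\rbar$ is not generic.

The aim of this paper is to construct such lifts from a single group-theoretic
invariant. Let $N\subset\GL_n$ be the group of upper triangular unipotent matrices and
let $T$ be the diagonal torus. We say that $\sigma$ is a \emph{Kostant weight} of a
sum of characters $\rbar$ if, for some ordering
$\rbar=\chi_1\oplus\dots\oplus\chi_n$, the character
\begin{equation}\label{eq:char}
\diag(t_1,\dots,t_n)\longmapsto\prod_{i=1}^n(\chi_i\eps^{\,i-1})(t_i)
\end{equation}
of $T(k)$ occurs in the continuous cohomology $H^*(N(\cO_K),\sigma)$. Here $\eps$ is
the mod~$p$ cyclotomic character, and we use local class field theory.

\begin{thm}\label{thm:main}
Let $\rbar:G_K\to\GL_n(\Fpbar)$ be a direct sum of characters. Let $\lambda$ be any
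regular Hodge type and $\tau$ any inertial type. If $\JH(\sigmabar(\lambda,\tau))$
contains a Kostant weight of $\rbar$, then $\rbar$ has a potentially crystalline lift
of Hodge type $\lambda$ and inertial type $\tau$.
\end{thm}

We stress that $K$ may be ramified, that $p$ may be $2$ or divide $n$, that $\tau$ may
be wild, and that nothing is assumed about the size of $\lambda$ or the ratios
$\chi_i/\chi_j$. In particular every Kostant weight lies in the set
$W^{\forall}_{\mathrm{cris}}(\rbar)$ of Gee, Herzig and Savitt \cite[\S5.1]{GHS}.

When $K$ is unramified and the highest weight is small compared with $p$, unipotent
cohomology is governed by Kostant's formula (see \cite{PT,Ron}), and the weights found
in this way correspond to lifts which are themselves sums of characters. The content
of the theorem is that every further class, including those which exist only in
characteristic~$p$, also gives rise to lifts.

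Let us compare this with earlier work. Explicit weights are built from reducible lifts
and from Jordan--H\"older factors of Weyl modules in \cite{GHS}, and lifts of certain
prescribed types are constructed in \cite{GHLS}. Le, Le Hung, Levin and Morra
\cite{LLLM,LLLMb} determine the weights of sufficiently generic semisimple
representations by means of local models. Bartlett, Le Hung and Levin \cite{BLL} prove
the Breuil--M\'ezard conjecture in minimal weight for $n=3$. In the opposite
direction, Bhatt, Gee and Kisin \cite{BGK} give a necessary condition for the
existence of crystalline lifts when $K$ is unramified, with no genericity hypothesis.

For $n=2$ and $p>2$ the Kostant weights of $\rbar$ are exactly the weights $W(\rbar)$
of \cite{CEGS} (Remark~\ref{rem:two}). Theorem~\ref{thm:main} also meets the bound of
\cite{BGK} for an unbounded family of weights in every dimension.

\begin{cor}\label{cor:sharp}
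Suppose that $p>2$, and let $\mu_1>\dots>\mu_n$ be integers. A sum of characters
$\rbar:G_{\Qp}\to\GL_n(\Fpbar)$ has a crystalline lift with Hodge--Tate weights
$p\mu_1,\dots,p\mu_n$ if and only if
$\rbar|_{I_{\Qp}}\cong\bigoplus_i\eps^{\,-\nu_i}$ for some weight $\nu$ of the
irreducible representation of $\GL_n/\Q$ of highest weight $\mu$.
\end{cor}

We deduce Theorem~\ref{thm:main} from a global result, Theorem~\ref{thm:induction},
which produces Serre weights for Eisenstein maximal ideals. Suppose that a generic
Hecke eigensystem for a unitary group of rank $n$ is induced from a character $\psi$
and an eigensystem $\m'$ in rank $n-2$. Then it has weight $\sigma$ whenever the
homology of the unipotent radical with coefficients in $\sigma$ contains $\psi$
tensored with a weight of $\m'$. No condition is imposed on $\m'$ at $p$.

The proof runs as follows. We realise $K$ as the completion at a place $v$ of a
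totally real field of large degree, and consider non-compact unitary Shimura varieties
with coefficients $\sigma^\vee$ at $v$ and infinite level at the other places above
$p$. Their boundary cohomology lies well below the middle degree. Together with the
vanishing theorem of Caraiani and Scholze and its extensions, this forces completed
homology to be concentrated in the middle degree and torsion free over the Iwasawa
algebra. It is therefore an exact functor of $\sigma$, and has positive rank as soon
as the boundary cohomology is nonzero in any degree. Positive rank gives automorphic
forms in characteristic zero. Finally, the cohomology of the unipotent radical appears
in the open stratum of the boundary, and cannot be cancelled by the other strata
because their Iwasawa modules have smaller dimension.

The use of auxiliary places above $p$ to control degrees in the boundary comes from
the degree-shifting arguments of \cite{ACC} and \cite{CN}, where it serves to prove
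local-global compatibility. The idea that torsion in boundary cohomology forces
Eisenstein congruences is due to Harder, and Ash and Doud \cite{AD} attach reducible
mod $p$ representations to boundary classes for $\GL_n/\Q$.

It is natural to ask whether $W(\rbar)$ is always equal to the set of Kostant weights.
We do not prove this, and we do not treat irreducible local representations. We also do
not prove that Kostant weights are automorphic for a given irreducible globalisation
of $\rbar$: our global representations are residually reducible when $n>2$.

\section{Notation and conventions}\label{sec:notation}

\subsubsection*{Galois theory}
Our coefficient field is a finite extension $E/\Qp$ with ring of integers $\cO$,
uniformiser $\varpi$ and residue field $\F$. We enlarge it whenever convenient. Artin
maps send uniformisers to geometric Frobenius elements, and we use them to identify
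Galois characters with characters of $K^\times$ or of id\`ele class groups. The
cyclotomic character $\varepsilon$ has Hodge--Tate weight $-1$. Thus a crystalline
character equal to $\prod_\kappa\kappa^{a_\kappa}$ on $\cO_K^\times$ has weight
$-a_\kappa$ at $\kappa:K\hookrightarrow E$.

\subsubsection*{Types and Serre weights}
Let $\lambda=(\lambda_\kappa)$ be a tuple of dominant weights of $\GL_n$, and let
$V_\lambda$ be the corresponding algebraic $E$-representation of $\GL_n(\cO_K)$. A de
Rham representation has \emph{Hodge type} $\lambda$ if its Hodge--Tate weights at
$\kappa$ are the $i-1-\lambda_{\kappa,i}$. For $n=2$ this is the normalisation of
\cite{CEGS}.

To an inertial type $\tau$, \cite[Thm.~3.7]{CEGGPS} attaches a smooth representation
$\sigma(\tau)$ of $\GL_n(\cO_K)$ with the following property. If an irreducible smooth
representation $\pi$ of $\GL_n(K)$ contains $\sigma(\tau)$, then $\rec(\pi)$ has zero
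monodromy operator and restricts to $\tau$ on inertia. We write
$\sigmabar(\lambda,\tau)$ for the semisimplified reduction of
$V_\lambda\otimes\sigma(\tau)$. A \emph{Serre weight} is an irreducible
$\F$-representation of $\GL_n(k)$.

\subsubsection*{Unipotent cohomology}
For a compact $p$-adic Lie group $N'$ and a finite-dimensional smooth
$\F$-representation $W$, put $H_j(N',W)=H^j(N',W^\vee)^\vee$. The group $N(\cO_K)$ is
a Poincar\'e duality group of dimension $D=[K:\Qp]\binom n2$, and $T(k)$ acts on
$H^D(N(\cO_K),\F)$ by the inverse of $\prod_i\eps(t_i)^{n+1-2i}$. So the character
\eqref{eq:char} occurs in $H^*(N(\cO_K),\sigma)$ if and only if
\begin{equation}\label{eq:hom}
\prod_{i=1}^n(\chi_i\eps^{\,n-i})(t_i)\quad\text{occurs in }H_*(N(\cO_K),\sigma).
\end{equation}

\subsubsection*{Dimensions}
Let $\pi$ be an admissible smooth $\F$-representation of a compact $p$-adic Lie group
$Q$. We write $\dim\pi$ for the canonical dimension of the Iwasawa module $\pi^\vee$.
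Equivalently, if $Q_0\subset Q$ is open and uniform, the space of
$Q_0^{p^j}$-invariants grows like $p^{j\dim\pi}$ \cite[\S2]{EP}. We use the following
standard facts.
\begin{itemize}
\item The dimension of an extension is the larger of the dimensions of its two
terms. Dimension is unchanged by inflation and by restriction to an open subgroup,
and is additive in external tensor products.
\item If $Q'\subset Q$ is closed, then $\dim\Ind_{Q'}^Q\pi=\dim\pi+\dim Q-\dim Q'$.
\item If $Q$ is uniform then $\F[[Q]]$ is a Noetherian local domain, and
$\dim\pi<\dim Q$ if and only if $\pi^\vee$ has rank zero.
\item If $Q$ is uniform and $M$ is a finitely generated $\F[[Q]]$-module of rank $a$,
then $\dim_\F M_{Q^{p^j}}=(a+o(1))[Q:Q^{p^j}]$ \cite{Har}.
\end{itemize}

\section{Unitary Shimura varieties and completed cohomology}\label{sec:setup}

In this section we fix our global data and recall the results that we need.

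\subsubsection*{Unitary groups}
Let $F=F^+F_0$, where $F^+$ is totally real of degree $g$ and $F_0$ is an imaginary
quadratic field in which $p$ splits. Write $c$ for complex conjugation and $\A^\infty$
for the finite ad\`eles of $F^+$. Let $v$ be a place of $F^+$ with $F^+_v=K$, and
$\tilde v$ a place of $F$ above it. Let $\Sigma$ be the set of the other places of
$F^+$ above $p$, and put $g'=g-[K:\Qp]$. Fix an odd prime $\ell\neq p$ which splits
completely in $F$.

Let $V_0$ be a totally definite Hermitian space over $F$ of dimension $m\ge1$. Let
$V_r$ be the sum of $V_0$ and $r$ hyperbolic planes, and $G_r$ its unitary group over
$F^+$. We put $n=m+2r$, drop the index $r$ when it is fixed, and always assume that
\begin{equation}\label{eq:large}
g\ge 2n[K:\Qp].
\end{equation}
The symmetric space $D_r$ of $G_r$ is Hermitian, of complex dimension
$d=d_r=gr(m+r)$. A place $u$ of $F$ which is split over $F^+$ identifies the
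corresponding local group with $\GL_n(F_u)$. We order bases so that the standard
isotropic subspaces have block upper triangular stabilisers.

Fix an integer $C\ge3$, prime to $p\ell$ and divisible by all primes other than $p$
that ramify in $F$, and a lattice in $V_0$ which is self-dual away from $C$. Adding
standard lattices in the hyperbolic planes gives a lattice in each $V_r$. Let $U^p$ be
the principal congruence subgroup of level $C$ away from $p$. For $j\ge2$ let
$H_j\subset G(F^+_\Sigma)$ be the principal congruence subgroup of level $p^j$. Put
$H=H_2$, which is uniform, and $\Lambda=\F[[H]]$. Set
\[
U_j=\GL_n(\cO_K)\times H_j\times U^p,\qquad
X_U=G(F^+)\backslash(D_r\times G(\A^\infty)/U).
\]
The groups $U_j$ are neat. A representation of $\GL_n(\cO_K)$ defines a local system
on $X_{U_j}$ through the place $\tilde v$.

Let $\GU$ be the group of unitary similitudes with rational multiplier. If
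$\widetilde U\subset\GU(\A_\Q^\infty)$ is neat and meets $G(\A^\infty)$ in $U$, then
$X_U$ is open and closed in the PEL Shimura variety of level $\widetilde U$. Indeed,
since $m\ge1$, the multiplier of an element of $\GU(\Q)$ is positive, and so it is $1$
if it lies in $\widehat\Z^\times$. This embedding commutes with the Hecke operators of
$G$ at primes which split in $F_0$.

\subsubsection*{Hecke algebras}
Let $\T=\T_r$ be the spherical Hecke $\cO$-algebra of $G_r$ at the primes not dividing
$pC$ which split in $F_0$. Let $\m\subset\T$ be a maximal ideal with residue field
$\F$. For each place $u$ of $F$ above one of these primes, $\m$ determines a
semisimple unramified representation $\rbar_{\m,u}:G_{F_u}\to\GL_n(\Fpbar)$, by the
Satake isomorphism in the normalisation $\pi\mapsto\rec(\pi\otimes|\det|^{(1-n)/2})$.
A representation $\rhobar$ of $G_F$ is \emph{attached} to $\m$ if its restrictions
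have these semisimplifications for almost all such $u$. These places have density one,
so $\m$ determines $\rhobar^{\mathrm{ss}}$.

We say that $\m$ is \emph{generic} if, for each $u\mid\ell$, the Frobenius eigenvalues
of $\rbar_{\m,u}$ satisfy $\alpha_i/\alpha_j\notin\{1,\ell\}$ for $i\ne j$. This is a
condition at $\ell$ only. It is preserved by the involution $\m\mapsto\m^\vee$ induced
by inversion in $G$.

\begin{thm}[Caraiani--Scholze, Koshikawa, Santos, Hamann--Lee]\label{thm:van}
Let $\m$ be generic. Let $U$ be a neat level which agrees with $U^p$ away from $pC$,
and let $W$ be a finite-dimensional smooth $\F$-representation of $U_v$. Then
$H^i(X_U,W)_\m=0$ for $i<d$, and $H^i_c(X_U,W)_\m=0$ for $i>d$.
\end{thm}

\begin{proof}
For PEL Shimura varieties of type A, constant coefficients, and a generic maximal
ideal at a completely split prime, this is \cite[Thm.~1.3]{HL}; see also
\cite{CS,Kos}. It therefore holds for $X_{U'}$ and $W$, where $U'\subset U$ is a
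sufficiently deep principal congruence subgroup whose level is supported on $pC$. The
Hochschild--Serre spectral sequence gives the first statement for $U$, and the second
follows by Poincar\'e duality.
\end{proof}

\begin{prop}\label{prop:galois}
Let $L$ be a stable lattice in $(V_\lambda\otimes\sigma(\tau))^\vee$. Suppose that
$H^*_c(X_{U_j},L)_\m[1/p]\to H^*(X_{U_j},L)_\m[1/p]$ is nonzero for some $j$. Then
there is a representation $\rho:G_F\to\GL_n(\Zpbar)$ whose reduction is attached to
$\m$, and whose restriction to $G_{F_{\tilde v}}$ is potentially crystalline of Hodge
type $\lambda$ and inertial type $\tau$.
\end{prop}

\begin{proof}
The group $\GU_{\Qp}$ is the product of $\mathbb G_m$ and general linear groups, so
the local system extends to the Shimura variety. Interior cohomology is accounted for
by the discrete spectrum \cite{BG}. Hence there is a discrete automorphic
representation $\Pi$ of $\GU$ which is cohomological for $V_\lambda^\vee$, contains
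$\sigma(\tau)$ at $\tilde v$, and has Hecke eigenvalues lifting $\m$.

By the main theorem of \cite{Shin}, $\Pi$ has a base change to $\GL_n/F$. This is an
isobaric sum of conjugate self-dual discrete representations, has the corresponding
infinitesimal character, and agrees with $\Pi$ above every prime which splits in
$F_0$, including $p$. By \cite{MW} it is an isobaric sum of twists of conjugate
self-dual cuspidal representations by powers of $|\det|$. As in the proof of
\cite[Thm.~2.3.3]{ACC}, let $\rho$ be the sum of the Galois representations attached
to these by \cite[Thm.~2.1.1]{BLGGT}. It is de Rham of Hodge type $\lambda$ at
$\tilde v$. By \cite{Car} its Frobenius semisimplified Weil--Deligne representation
there is $\rec(\Pi_{\tilde v}\otimes|\det|^{(1-n)/2})$, which has inertial type $\tau$
and zero monodromy.
\end{proof}

\subsubsection*{Completed cohomology}
Let $W$ be a finite-dimensional smooth $\F$-representation of $\GL_n(\cO_K)$. We
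complete at $\Sigma$ only, and put
\[
\tH^i(X,W)=\varinjlim_jH^i(X_{U_j},W).
\]
This is an admissible representation of $H$. There is a perfect complex $P$ of
$\Lambda$-modules, with an action of $\T$ in the derived category, such that $H_i(P)$
is dual to $\tH^i(X,W)$ and $\F[H/H_j]\otimes^{\mathbf L}_\Lambda P$ is dual to
$R\Gamma(X_{U_j},W)$. Localisation at $\m$ cuts out a direct summand of $P$; see
\cite{CE} and \cite[\S2]{GN}. The same holds for compactly supported cohomology and
for the cohomology of the Borel--Serre boundary $\partial X$, and there is a long exact
sequence
\begin{equation}\label{eq:les}
\cdots\to\tH^i_c(X,W)\to\tH^i(X,W)\to\tH^i(\partial X,W)\to\tH^{i+1}_c(X,W)\to\cdots.
\end{equation}
In each case the Euler characteristic at level $U_j$ is $[H:H_j]$ times the
alternating sum of the $\Lambda$-ranks of the duals of the completed groups.

\section{Two bounds for the boundary}\label{sec:boundary}

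Suppose that $r\ge1$. For $1\le a\le r$ let $P_a=M_aN_a$ be the stabiliser of the
standard isotropic subspace of dimension $a$. Then
\[
M_a=\Res_{F/F^+}\GL_a\times G_{r-a},\qquad\dim N_a=a(2n-3a).
\]
The faces of the Borel--Serre boundary \cite{BS} are indexed by nonempty flags of
nonzero isotropic subspaces. Let $\partial_a\subset\partial X$ be the union of the
faces for which the largest member of the flag has dimension $a$. The closure of a
face is obtained by refining its flag, so $\bigcup_{b\ge a}\partial_b$ is closed. In
particular $\partial_1$ is open.

Let $\overline D_{\GL_a}$ be the Borel--Serre bordification of
$\GL_a(F\otimes\R)/U(a)^g\R_{>0}$, which has dimension $ga^2-1$. Let $Y_a$ be the
tower of ad\`elic quotients of $\overline D_{\GL_a}\times D_{r-a}$ for the group $M_a$.
We write $\T_{M_a}$ for the spherical Hecke algebra of $M_a$ at the same primes as
before, and $\T\to\T_{M_a}$ for the unnormalised Satake map.

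Choose representatives $x$ for the finite set
$P_a(\A^\infty)\backslash G(\A^\infty)/U_2$, including $x=1$. By the Iwasawa
decomposition we may take them to be trivial at $v$ and away from $pC$. Put
$Q_x=P_a(F^+_\Sigma)\cap xHx^{-1}$. Let $\tH^*_c(Y_{a,x},-)$ denote compactly supported
cohomology of $Y_a$, completed at $\Sigma$, where the level is $M_a(\cO_K)$ at $v$ and
is the image of $P_a(\A^{\infty,p})\cap xU^px^{-1}$ away from $p$.

\begin{lem}\label{lem:strata}
There is a $\T$-equivariant isomorphism
\[
\tH^i_c(\partial_a,W)\cong\bigoplus_x\Ind_{Q_x}^{xHx^{-1}}A^i_{a,x},
\]
where $A^*_{a,x}$ is the abutment of a spectral sequence of
$\T_{M_a}[Q_x]$-modules
\begin{equation}\label{eq:ss}
E_2^{i,j}=\tH^i_c\bigl(Y_{a,x},H^j(N_a(\cO_K),W)\bigr)\Longrightarrow A^{i+j}_{a,x}.
\end{equation}
\end{lem}

\begin{proof}
This is the usual description of a boundary stratum; compare \cite[\S3]{NT} and
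\cite[\S4.1]{CN}. The faces whose flags end in the standard $a$-dimensional subspace
have union $N_a(F^+\otimes\R)\times\overline D_{\GL_a}\times D_{r-a}$. By Witt's
theorem $\partial_a$ is the ad\`elic quotient induced from this $P_a(F^+)$-space. At
infinite level the nilmanifold fibres become $N_a(F^+)\backslash N_a(\A_{F^+})$, which
is $\F$-acyclic. So the compactly supported cohomology complex of $\partial_a$ at
infinite level is the unnormalised smooth induction from $P_a(\A^\infty)$ of the
inflation of that of $Y_a$. Tensor with $W$ and take derived invariants under
$\GL_n(\cO_K)\times U^p$. The Mackey formula gives the direct sum. The
Hochschild--Serre spectral sequence for the unipotent radical gives \eqref{eq:ss},
since compact subgroups of $N_a(\A^{\infty,p})$ have pro-order prime to $p$.
\end{proof}

Let $\delta$ be the dimension of the closure of $\cO_F^\times$ in
$(F\otimes_{F^+}F^+_\Sigma)^\times$. Its value will play no role.

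\begin{prop}\label{prop:bounds}\leavevmode
\begin{enumerate}
\item Each term of \eqref{eq:ss} has dimension at most $g'\dim M_a-\delta$, and
\[
\dim\tH^i_c(\partial_a,W)\le\dim H-g'a(2n-3a)-\delta.
\]
In particular the dual of $\tH^i(\partial X,W)$ has rank zero.
\item If $\m$ is generic, then $\tH^i(\partial X,W)_\m=0$ for $i\ge d$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Regard $z\in\cO_F^\times$ as a scalar in $\GL_a(F)\subset M_a(F^+)$. Translation by
the finite part of $z$ on $Y_a$ agrees with translation by $z_\infty^{-1}$. This is
properly homotopic to the identity, compatibly with the ad\`elic action, because
$(F\otimes\R)^\times$ is connected and central. For $z$ in a subgroup of finite index,
the components of $z$ away from $\Sigma$ lie in the level subgroup and act trivially on
$H^j(N_a(\cO_K),W)$. So $z_\Sigma$ acts trivially on $E_2^{i,j}$. Thus $Q_x$ acts on
$E_2^{i,j}$ through a quotient of dimension $g'\dim M_a-\delta$. The second bound
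follows, since induction adds $g'\dim N_a$ and $\dim H=g'(\dim M_a+2\dim N_a)$.

(2) A maximal ideal of $\T_{M_a}$ lying over $\m$ restricts to a generic ideal of
$\T_{r-a}$. At a product level and with constant coefficients, the K\"unneth formula
and Theorem~\ref{thm:van} therefore show that $H^i_c(Y_a,\F)_\m$ vanishes for
$i>ga^2-1+d_{r-a}$. (When $a=r$ the second factor is finite and the theorem is not
needed.) This bound persists at any of our levels and for any of our coefficients, by
the spectral sequence $H_s(\Delta,H^t_c)\Rightarrow H^{t-s}_c$ of a finite covering
with group $\Delta$. The group $N_a(\cO_K)$ has cohomological dimension
$[K:\Qp]a(2n-3a)$. So $\tH^i_c(\partial_a,W)_\m=0$ once
\[
i\ge ga^2+d_{r-a}+[K:\Qp]\,a(2n-3a).
\]
Now $d_r-d_{r-a}=ga(n-a)$, so it suffices to have $g(n-2a)\ge[K:\Qp](2n-3a)$. This
follows from \eqref{eq:large}, because $n-2a\ge m\ge1$.
\end{proof}

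\section{Serre weights of generic maximal ideals}\label{sec:weights}

Let $r\ge0$, and let $\m\subset\T_r$ be generic. For a finite-dimensional smooth
$\F$-representation $\sigma$ of $\GL_n(\cO_K)$, put
\[
M_\m(\sigma)=\bigl(\tH^d(X,\sigma^\vee)_\m\bigr)^\vee,\qquad
\mu_\m(\sigma)=\operatorname{rank}_\Lambda M_\m(\sigma).
\]
Let $W(\m)$ be the set of Serre weights $\sigma$ with $\tH^*(X,\sigma^\vee)_\m\ne0$.

\begin{prop}\label{prop:conc}\leavevmode
\begin{enumerate}
\item We have $\tH^i(X,\sigma^\vee)_\m=0$ for $i\ne d$, and $M_\m(\sigma)$ is torsion
free over $\Lambda$. Consequently $M_\m$ is an exact functor, $\mu_\m$ is additive,
and a Serre weight $\sigma$ lies in $W(\m)$ if and only if $\mu_\m(\sigma)>0$.
\item The dual of $\tH^i_c(X,\sigma^\vee)_\m$ has rank $\mu_\m(\sigma)$ if $i=d$, and
rank zero otherwise.
\item If $\mu_\m(\sigma)=0$, then $\tH^*(\partial X,\sigma^\vee)_\m=0$.
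\end{enumerate}
\end{prop}

\begin{proof}
(1) Theorem~\ref{thm:van} gives the vanishing for $i<d$. For $i>d$ both neighbours of
$\tH^i(X,\sigma^\vee)_\m$ in \eqref{eq:les} vanish, by Theorem~\ref{thm:van} and
Proposition~\ref{prop:bounds}(2). (If $r=0$ the boundary is empty.)

Let $P_c$ be the perfect complex computing the dual of $\tH^*_c(X,\sigma^\vee)_\m$. As
$\Lambda$ is local, we may represent it by a minimal complex of finite free modules.
The rank of its term in homological degree $i$ is then
$\dim_\F H^i_c(X_{U_2},\sigma^\vee)_\m$, which is zero for $i>d$. So $H_d(P_c)$ is a
submodule of a free module. Since $\tH^d(\partial X,\sigma^\vee)_\m=0$, the dual of
\eqref{eq:les} embeds $M_\m(\sigma)$ in $H_d(P_c)$.

(2) This follows from (1), \eqref{eq:les} and Proposition~\ref{prop:bounds}(1).

(3) By (1) we have $\tH^*(X,\sigma^\vee)_\m=0$. By (2) the Euler characteristic of
$H^*_c(X_{U_2},\sigma^\vee)_\m$ is zero. This space is Poincar\'e dual to
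$H^*(X_{U_2},\sigma)_{\m^\vee}$, whose Euler characteristic is
$(-1)^d\mu_{\m^\vee}(\sigma^\vee)$. Applying (1) to $\m^\vee$ and $\sigma^\vee$, we
find that $\tH^*(X,\sigma)_{\m^\vee}=0$. The corresponding perfect complex is then
zero, so $H^*(X_{U_j},\sigma)_{\m^\vee}=0$ for all $j$. By duality
$\tH^*_c(X,\sigma^\vee)_\m=0$, and we conclude by \eqref{eq:les}.
\end{proof}

\begin{cor}\label{cor:lift}
Suppose that $W(\m)$ meets $\JH(\sigmabar(\lambda,\tau))$. Then there is a
representation $\rho$ as in the conclusion of Proposition~\ref{prop:galois}.
\end{cor}

\begin{proof}
Let $L$ be as in that proposition. By Proposition~\ref{prop:conc}(1), the number
$\mu=\mu_\m((L/\varpi)^\vee)$ is positive. The complex $R\Gamma(X_{U_j},L)_\m$ is
perfect over $\cO$, so its two fibres have the same Euler characteristic, namely
$(-1)^d\mu[H:H_j]$. Hence
\[
\dim_EH^*(X_{U_j},L)_\m[1/p]\ge\mu[H:H_j].
\]
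On the other hand, the perfect complex attached to $\partial X$ and $L/\varpi$ has
homology of rank zero. Applying the last fact of Section~\ref{sec:notation} to the
cokernels of its differentials gives
\[
\dim_EH^*(\partial X_{U_j},L)[1/p]\le\dim_\F H^*(\partial X_{U_j},L/\varpi)=o([H:H_j]).
\]
For large $j$, restriction to the boundary therefore has a nonzero kernel on
$H^*(X_{U_j},L)_\m[1/p]$. This is the hypothesis of Proposition~\ref{prop:galois}.
\end{proof}

\section{Serre weights of Eisenstein maximal ideals}\label{sec:eis}

Suppose that $r\ge1$, so that $M_1=\Res_{F/F^+}\GL_1\times G_{r-1}$. Let
$\psi:F^\times\backslash\A_F^\times\to\F^\times$ be a continuous character whose
conductor away from $p$ divides $C$, and let $\m'$ be a maximal ideal of $\T_{r-1}$.
The pair $(\psi,\m')$ defines a maximal ideal $\n\subset\T_{M_1}$. Let
$\m\subset\T_r$ be its pullback.

An element $z$ of the first factor of $M_1$ acts by $z$ and $(z^c)^{-1}$ on the two
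isotropic lines of the last hyperbolic plane. At a split place $u$, therefore, $M_1$
is the Levi subgroup of type $(1,n-2,1)$, and $\psi$ gives the character
$\psi_u(t_1)(\psi^c)_u(t_n)^{-1}$ of its outer blocks. Computing the parameter of an
unnormalised induction, we find that
\begin{equation}\label{eq:eis}
\rbar_{\m,u}=\psi_u\eps^{\,1-n}\oplus(\rbar_{\m',u}\otimes\eps^{\,-1})\oplus(\psi^c)_u^{-1}.
\end{equation}
We write $\psi_v$ for the character
$\psi_{\tilde v}(t_1)(\psi^c)_{\tilde v}(t_n)^{-1}$ of
$\cO_K^\times\times\cO_K^\times$.

\begin{thm}\label{thm:induction}
Suppose that $\m$, and hence $\m'$, is generic. Let $\sigma$ be a Serre weight such
that the $M_1(\cO_K)$-representation $H_*(N_1(\cO_K),\sigma)$ has a Jordan--H\"older
factor $\psi_v\otimes\sigma'$ with $\sigma'\in W(\m')$. Then $\sigma\in W(\m)$.
\end{thm}

\begin{proof}
We will show that the bound of Proposition~\ref{prop:bounds}(1) is attained for $a=1$,
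using the summand $x=1$. The level of $Y_{1,1}$ is a product, so
$Y_{1,1}=Z\times X'$, where $Z$ is the tower for $\GL_1/F$ and $X'$ is the tower of
Section~\ref{sec:setup} for $G_{r-1}$. Put $d'=d_{r-1}$. Call an admissible
representation of $Q_1$ \emph{negligible} if its dimension is less than
\[
g'\dim M_1-\delta=(2g'-\delta)+g'(n-2)^2.
\]
Negligible representations form a Serre subcategory.

\emph{Step 1: the tower $Z$.} Let $\theta$ be an $\F$-valued character of
$\cO_K^\times\times\cO_K^\times$. As in the proof of
Proposition~\ref{prop:bounds}(1), the finite id\`eles act on $\tH^i(Z,\theta^{-1})$
through the id\`ele class group, and this representation has dimension at most
$2g'-\delta$. The local units above $v$ act on it by $\theta$. By the Chebotarev
density theorem its localisation at $\psi$ vanishes unless $\theta=\psi_v$.

Suppose that $\theta=\psi_v$. Let $H_Z$ be the principal congruence subgroup of level
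$p^2$ in $(F\otimes_{F^+}F_\Sigma^+)^\times$. It has finitely many orbits on the
profinite group of components of the tower of level $\ker\theta$ at $v$. These orbits
have a common stabiliser $\Gamma$, of dimension $\delta$. So the dual of
$\tH^0(Z,\theta^{-1})_\psi$ is a direct summand of a finite free module over the local
ring $\F[[H_Z/\Gamma]]$, and is therefore free. It is nonzero, because $\psi$ is itself
a class in $\tH^0(Z,\theta^{-1})_\psi$. Hence its dimension is exactly $2g'-\delta$.

\emph{Step 2: the Levi subgroup.} For a finite-dimensional smooth representation $W$ of
$M_1(\cO_K)$, put $B^i(W)=\tH^i_c(Z\times X',W^\vee)_\n$. Call an irreducible
representation \emph{good} if it is $\psi_v\otimes\sigma'$ with $\sigma'\in W(\m')$. We
claim that:
\begin{enumerate}
\item[(a)] $B^i(W)$ is negligible for $i<d'$;
\item[(b)] if $W$ has no good Jordan--H\"older factor, every $B^i(W)$ is negligible;
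\item[(c)] if $W$ has a good Jordan--H\"older factor, $B^{d'}(W)$ is not negligible.
\end{enumerate}
If $W=\theta\otimes\sigma'$ is irreducible, then
\[
B^*(W)=\tH^*(Z,\theta^{-1})_\psi\otimes\tH^*_c(X',\sigma'^\vee)_{\m'},
\]
and the claims follow from Step 1 and Proposition~\ref{prop:conc}(1),(2) for $\m'$.
Statements (a) and (b) follow in general by d\'evissage. For (c), choose a quotient
$W_1$ of $W$ with a good subrepresentation $W_2$ such that $W_1/W_2$ has no good
factor. Modulo negligible representations, $B^{d'}(W_1)\to B^{d'}(W_2)$ is an
isomorphism by (b), and $B^{d'}(W_1)\to B^{d'}(W)$ is injective by (a).

\emph{Step 3: the open stratum.} Localise \eqref{eq:ss} at $\n$, taking $a=1$, $x=1$
and coefficients $\sigma^\vee$. We get $E_2^{i,j}=B^i(H_j(N_1(\cO_K),\sigma))$. Let
$j_0$ be minimal such that $H_{j_0}(N_1(\cO_K),\sigma)$ has a good factor. By Step 2,
$E_2^{i,j}$ is negligible if $i<d'$ or $j<j_0$, while $E_2^{d',j_0}$ is not. Every
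differential into or out of position $(d',j_0)$ thus has negligible source or target
respectively, and so $(A^{d'+j_0}_{1,1})_\n$ is not negligible. It is a direct summand
of $(A^{d'+j_0}_{1,1})_\m$. By Lemma~\ref{lem:strata},
\begin{equation}\label{eq:exact}
\dim\tH_c^{d'+j_0}(\partial_1,\sigma^\vee)_\m=\dim H-g'(2n-3)-\delta.
\end{equation}

\emph{Step 4: the other strata.} For $2\le a\le r$ we have
\[
a(2n-3a)-(2n-3)=(a-1)(2n-3a-3)>0,
\]
since $2n-3a-3\ge2m+r-3\ge1$. By Proposition~\ref{prop:bounds}(1), each
$\tH^i(\partial X\setminus\partial_1,\sigma^\vee)$ therefore has dimension strictly
less than \eqref{eq:exact}. The long exact sequence of the open subset
$\partial_1\subset\partial X$ now shows that
$\tH^{d'+j_0}(\partial X,\sigma^\vee)_\m\ne0$. By Proposition~\ref{prop:conc}(3) we
have $\mu_\m(\sigma)>0$.
\end{proof}

\section{Potentially crystalline lifts of sums of characters}\label{sec:main}

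We prove Theorem~\ref{thm:main} by applying Theorem~\ref{thm:induction} repeatedly.
The argument above needs $m\ge1$, so we start from $m=1$ when $n$ is odd and from
$m=2$ when $n$ is even.

\begin{lem}\label{lem:base}
Let $m\in\{1,2\}$, let $\rbar_0$ be a sum of $m$ characters of $G_K$, and let
$\sigma_0$ be a Kostant weight of $\rbar_0$. Then there are $F$, $\tilde v$, $\ell$ and
$V_0$ as in Section~\ref{sec:setup}, with $g$ arbitrarily large, having the following
property. For every sufficiently divisible $C$ prime to $p\ell$, there is a generic
$\m_0\subset\T_0$ with $\sigma_0\in W(\m_0)$, to which is attached a representation
$\rhobar_0$, independent of $C$, with $\rhobar_0|_{G_{F_{\tilde v}}}\cong\rbar_0$.
\end{lem}

\begin{proof}
By Krasner's lemma there is a totally real field $F^+$ with a completion
$F_v^+\cong K$. We can make its degree large by composing with a totally real field in
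which $p$ splits completely. Choose any $F_0$, and let $V_0=F^m$ with the standard
form. Recall that there is an id\`ele class character of finite order with prescribed
finite order components at finitely many finite places \cite[Lem.~4.1.1]{CHT}.

If $m=1$, choose any $\ell$, and an $\F$-valued character $\psi_0$ which is unramified
above $\ell$, equal to $\rbar_0$ at $\tilde v$, and trivial at $\tilde v^c$. Its
restriction to $G_0(\A^\infty)$ is an eigenform of weight $\sigma_0$, with attached
character $\psi_0/\psi_0^c$. The genericity condition is empty.

Suppose that $m=2$. By Lemma~\ref{lem:two} there are $\lambda$ and crystalline
characters $\widetilde\chi_1,\widetilde\chi_2$ such that $V_\lambda$ reduces to
$\sigma_0$ and $\widetilde\chi_1\oplus\widetilde\chi_2$ is a lift of $\rbar_0$ of Hodge
type $\lambda$. Let $F'/F$ be the quadratic extension obtained by adjoining a real
quadratic field, not contained in $F$, in which $p$ splits. By
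\cite[Lem.~A.2.5]{BLGGT} there is a $p$-adic character $\theta$ of $G_{F'}$ with
$\theta\theta^c=\varepsilon^{-1}$ and with the following restrictions to inertia. At the
two places above $\tilde v$ they are those of $\widetilde\chi_1$ and
$\widetilde\chi_2$. At the two places above any other place of $F$ inducing the same
place of $F_0$ as $\tilde v$, they are $1$ and $\varepsilon^{-1}$.

Choose an odd $\ell\ne p$ which splits completely in $F'$ and above which $\theta$ is
unramified. We multiply $\theta$ by $\phi/\phi^c$, where $\phi$ has finite order and
suitable unramified components above $p\ell$. In this way we arrange that the
reduction $\rhobar_0$ of $\Ind_{G_{F'}}^{G_F}\theta$ restricts to $\rbar_0$ at
$\tilde v$ and satisfies the genericity condition above $\ell$.

Next replace $F^+$ by a totally real extension, linearly disjoint from $F'$, in which
the places above $p\ell$ split completely. By \cite[Lem.~4.1.2]{CHT} we can choose it
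so that $F'/F^+$ becomes unramified at all finite places and $\theta$ becomes
unramified away from $p$. Then $\Ind\theta$ has distinct Hodge--Tate weights. By
automorphic induction it is attached to an everywhere unramified, regular algebraic,
conjugate self-dual cuspidal representation of $\GL_2/F$. The group $G_0$ is now
quasi-split at all finite places, so this representation descends to $G_0$, compatibly
at the split places \cite[Thm.~5.4]{Lab}. For sufficiently divisible $C$ we obtain an
eigenform of level $U_2$ with coefficients in $V_\lambda^\vee$. Reducing it modulo
$\varpi$ gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $n=m+2r$ with $m\in\{1,2\}$. Let $\sigma\in\JH(\sigmabar(\lambda,\tau))$ satisfy
\eqref{eq:hom} for $\rbar=\chi_1\oplus\dots\oplus\chi_n$. For $0\le s\le r$ put
$n_s=m+2s$, and consider the ordered sum of $n_s$ characters
\[
\rbar_s=(\chi_{r-s+1}\oplus\dots\oplus\chi_{n-r+s})\otimes\eps^{\,r-s}.
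\]
The character which \eqref{eq:hom} attaches to $\rbar_s$ is the restriction to the
middle $n_s$ coordinates of the character attached to $\rbar$.

We define Serre weights $\sigma_s$ for $\GL_{n_s}(k)$, satisfying \eqref{eq:hom} for
$\rbar_s$, by descending induction from $\sigma_r=\sigma$. Given $\sigma_s$ with
$s\ge1$, let $N_1\subset N\subset\GL_{n_s}$ be the unipotent radical of type
$(1,n_s-2,1)$, and let $N'=N/N_1$. By the Hochschild--Serre spectral sequence and
d\'evissage, our character occurs in $H_*(N'(\cO_K),W)$ for some Jordan--H\"older
factor $W$ of $H_*(N_1(\cO_K),\sigma_s)$. Write $W=\theta_s\otimes\sigma_{s-1}$. Then
$\sigma_{s-1}$ satisfies \eqref{eq:hom} for $\rbar_{s-1}$. If $\alpha_s$ and $\beta_s$
are the first and last summands of $\rbar_s$, then
$\theta_s=(\alpha_s\eps^{\,n_s-1},\beta_s)$ on $\cO_K^\times\times\cO_K^\times$.

Apply Lemma~\ref{lem:base} to $\rbar_0$ and $\sigma_0$, with $g\ge2n[K:\Qp]$. For
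$s=1,\dots,r$ choose an $\F$-valued id\`ele class character $\psi_s$ of $F$ such that
$\psi_s$ and $(\psi_s^c)^{-1}$ restrict at $\tilde v$ to $\alpha_s\eps^{\,n_s-1}$ and
$\beta_s$ respectively. Put
\[
\rhobar_s=\psi_s\eps^{\,1-n_s}\oplus(\rhobar_{s-1}\otimes\eps^{\,-1})\oplus(\psi_s^c)^{-1}.
\]
We take $\psi_s$ to be unramified above $\ell$, and prescribe its values there so that
$\rhobar_s$ satisfies the genericity condition. This is possible because, choosing the
values one at a time, only finitely many elements of $\Fpbar^\times$ are excluded at
each step. By construction $\rhobar_s|_{G_{F_{\tilde v}}}\cong\rbar_s$.

Now take $C$ sufficiently divisible for Lemma~\ref{lem:base} and for all the
$\psi_s$. Let $\m_s$ be the pullback of $(\psi_s,\m_{s-1})$. By \eqref{eq:eis}, $\m_s$
is generic and $\rhobar_s$ is attached to it. Since $\sigma_0\in W(\m_0)$,
Theorem~\ref{thm:induction} shows inductively that $\sigma_s\in W(\m_s)$. In particular
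$\sigma\in W(\m_r)$.

Corollary~\ref{cor:lift} now provides a potentially crystalline representation of
$G_K$, of Hodge type $\lambda$ and inertial type $\tau$, whose reduction has
semisimplification $\rbar$. It is defined over a finite extension of $E$. Choose a
basis in which its reduction is upper triangular, and conjugate by a diagonal matrix
whose successive ratios have small positive valuation. This gives a $\Zpbar$-lattice
with reduction exactly $\rbar$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sharp}]
Suppose that there is a lift. By \cite[Thm.~1.2]{BGK}, in the form established there
for sums of characters (see the introduction to that paper), we have
$\rbar|_{I_{\Qp}}\cong\bigoplus\eps^{\,-\xi_i}$ for a dominant weight
$\xi\uparrow p\mu$. Thus $\xi\le p\mu$, and $\xi$ lies in the orbit of $p\mu$ under
the $p$-dilated affine Weyl group. So $\xi=p\nu$ with $\nu\le\mu$ dominant, and the
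condition holds because $\eps^{\,p}=\eps$.

Conversely, put $\eta=(0,-1,\dots,1-n)$ and $\mu^*=(-\mu_n,\dots,-\mu_1)$. The required
Hodge type is $\lambda=(p-1)\eta+p(\mu^*-\eta)$. Let $\mathrm{St}$ be the Steinberg
representation of $\GL_n(\F_p)$, and $W$ the reduction of the Weyl module of highest
weight $\mu^*-\eta$. By the Weyl character formula, the reduction of $V_\lambda$ has the
same Jordan--H\"older factors as $\mathrm{St}\otimes W$.

The restriction of $\mathrm{St}$ to the Borel subgroup is induced from the trivial
character of $T(\F_p)$. Since $p>2$, the kernel $N(p)$ of $N(\Z_p)\to N(\F_p)$ is
uniform. Shapiro's lemma and Lazard's computation of the cohomology of a uniform group
give
\[
H^*(N(\Z_p),\mathrm{St}\otimes W)=H^*(N(p),\F)\otimes W
=\textstyle\bigwedge^*(\operatorname{Lie}N_\F)^\vee\otimes W
\]
as representations of $T(\F_p)$. The exterior algebra has the same weights as
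$V_\eta$, translated by $-\eta$. As $V_{\mu^*}\subset V_\eta\otimes V_{\mu^*-\eta}$,
the right hand side contains the character $-\nu-\eta$ for every weight $\nu$ of
$V_\mu$. This is the character \eqref{eq:char} of $\rbar$. By d\'evissage some
Jordan--H\"older factor of $\mathrm{St}\otimes W$ is a Kostant weight of $\rbar$, and
Theorem~\ref{thm:main} applies.
\end{proof}

\appendix
\section{A lemma in dimension two}

\begin{lem}\label{lem:two}
Let $\sigma$ be a Kostant weight of $\rbar=\chi_1\oplus\chi_2$. Then there is a
$\lambda$ such that $V_\lambda$ reduces to $\sigma$, and $\rbar$ has a lift of Hodge
type $\lambda$ which is a sum of two crystalline characters.
\end{lem}

\begin{proof}
Write $\sigma=\bigotimes_j\sigma_j$, where $j$ runs over the embeddings
$k\hookrightarrow\F$ and $\sigma_j$ is a twist of $\operatorname{Sym}^{s_j}$ with
$0\le s_j\le p-1$. For one embedding $\kappa$ above each $j$, let $\lambda_\kappa$ be the
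highest weight of $\sigma_j$. Put $\lambda_\kappa=0$ for the others. Then $V_\lambda$
reduces to $\sigma$.

Let $\pi$ be a uniformiser of $K$ and $e$ its ramification index. The decomposition
$N(\cO_K)=\bigoplus_{i=0}^{e-1}\pi^iW(k)$ is stable under the Teichm\"uller lift of
$T(k)$, and the summands with $i>0$ act trivially on $\sigma$. By the K\"unneth
formula it suffices to study $H^*(W(k),\sigma)$ and $H^*(W(k),\F)$.

Write $\F[[W(k)]]=\F[[(Y_j)_j]]$, with $T(k)$-eigenvectors $Y_j$ such that
$[x]-1\equiv\sum_jj(\bar x)Y_j$ modulo the square of the maximal ideal. The Koszul
complex of the $Y_j$ computes $H^*(W(k),\sigma)$. Filter $\sigma$ by the total height of
its weight vectors. On the associated graded, $Y_j$ acts by the raising operator of
$\sigma_j$, whose kernel and cokernel are one-dimensional because $s_j<p$. So the graded
Koszul complex is a tensor product of two-term complexes. If $\sigma_j$ has highest
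weight $(a,b)$, the $j$th of these has cohomology of weights $(a,b)$ and $(b-1,a+1)$.
The same applies to the trivial representation.

It follows that, for a suitable ordering of the $\chi_i$, the character \eqref{eq:char}
is $\prod_\kappa\bar\kappa^{\nu_\kappa}$, where each
$(\nu_{\kappa,1},\nu_{\kappa,2}-1)$ is a permutation of
$(\lambda_{\kappa,1},\lambda_{\kappa,2}-1)$. Take crystalline characters equal to
$\prod\kappa^{\nu_{\kappa,1}}$ and $\prod\kappa^{\nu_{\kappa,2}-1}$ on $\cO_K^\times$.
Their sum has Hodge type $\lambda$, and after unramified twists they lift $\chi_1$ and
$\chi_2$.
\end{proof}

\begin{rem}\label{rem:two}
All of the characters listed in this proof do occur. Indeed the associated graded of
$\sigma$ is $\F[(Y_j)_j]/(Y_j^{s_j+1})_j$, so $\sigma$ is a complete intersection
quotient of $\F[[W(k)]]$, and its Koszul cohomology has total dimension
$2^{[k:\F_p]}$. Thus the converse of Lemma~\ref{lem:two} holds for the $\lambda$ chosen
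in its proof. For $p>2$, the description of $W(\rbar)$ in \cite{GLS} then shows that
the Kostant weights of $\chi_1\oplus\chi_2$ are exactly its Serre weights.
\end{rem}

\end{document}
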